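\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\norm}[2]{\|#1\|_{#2}}

\title{Uniqueness of weak solutions with bounded mass for the mass-critical nonlinear Schr\"odinger equation in dimensions one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every distributional solution of the defocusing cubic Schr\"odinger equation on $\R^2$ in the class $L^\infty_tL^2_x\cap L^3_{t,x}$ is the solution constructed by Dodson. These two conditions say only that the mass is bounded and the nonlinearity is integrable. No Strichartz norm, positive regularity, continuity in time or conservation law is assumed. The same holds for the quintic equation on $\R$, and for planar Hamiltonian systems with a nonnegative quartic potential. For the focusing equation, uniqueness holds when the mass never exceeds that of the ground state, and it fails under any larger bound.

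The main new ingredient is a scale-invariant Strichartz inequality with forcing in $L^1_{t,x}$, which is not a dual Strichartz space. Its proof combines a double Duhamel identity with a Haar expansion of the solution, in a time variable defined by the forcing. We also prove that approximate solutions converge when their residuals tend to zero in $L^1_{t,x}$ and their mass does not increase in the limit.
\end{abstract}

\tableofcontents

\section{Introduction and statement of the main results}

\subsection{The defocusing mass-critical NLS}
Throughout the paper,
\begin{equation*}
 d\in\{1,2\},\qquad p=1+\frac4d,\qquad q=p+1,\qquad \alpha=\frac2d=\frac{p-1}{2}\ge1 .
\end{equation*}
The main case is $d=2$, where $(p,q,\alpha)=(3,4,1)$. We study
\begin{equation}\label{nls}
 \ii\partial_tu+\Delta u=|u|^{p-1}u,\qquad (t,x)\in I\times\R^d,
\end{equation}
on a compact time interval $I$. Its scaling preserves the mass $\norm{u}{L^2}^2$.

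A distributional solution is called \emph{strong} if
\begin{equation*}
 u\in C(I;L^2(\R^d))\cap L^{q}(I\times\R^d),
\end{equation*}
and \emph{weak} if
\begin{equation}\label{weak}
 u\in L^\infty(I;L^2(\R^d))\cap L^{p}(I\times\R^d).
\end{equation}
Strong solutions are weak, by H\"older's inequality. A weak solution has a representative that is weakly continuous in $L^2$ (Lemma~\ref{lem:rep}). We always use it, so initial data are well defined.

Dodson~\cite{D1,D2} proved that every $L^2$ datum has a unique global strong solution. This leaves open whether the equation itself determines the solution, or whether the auxiliary $L^q$ condition is needed to select it. The exponent $p$ in \eqref{weak} is the least for which the nonlinearity is a locally integrable function. It is supercritical for the scaling, and it gives no control of $u$ in any Strichartz space. We show that it nevertheless suffices.

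\begin{theorem}[Uniqueness at critical regularity]\label{thm:main}
Every weak solution of \eqref{nls} is strong. Consequently, for every $u_0\in L^2(\R^d)$ and $T>0$, there is exactly one weak solution on $[0,T]$ with $u(0)=u_0$, and it conserves mass.
\end{theorem}

The theorem rests on a linear estimate. For $\lambda>0$, put
\begin{equation*}
 \Phi_\lambda(v):=\int_I\int_{\R^d}|v|^{p}\min\{|v|,\lambda\}\dd x\dd t .
\end{equation*}
This quantity measures $v$ in $L^q$ below the height $\lambda$, and in $L^p$ above it.

\begin{theorem}[Strichartz inequality with integrable forcing]\label{thm:linear}
Suppose that $v\in L^\infty(I;L^2)$ and $(\ii\partial_t+\Delta)v=G\in L^1(I\times\R^d)$. Let $M=\norm{v}{L^\infty(I;L^2)}^2$. Then, for every $\lambda>0$,
\begin{equation}\label{linear}
 \Phi_\lambda(v)\lesssim M^{\alpha}\bigl(M+\lambda\norm{G}{L^1(I\times\R^d)}\bigr),
\end{equation}
with an absolute implicit constant.
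\end{theorem}

\begin{remark}
When $G=0$, letting $\lambda\to\infty$ recovers the $L^q$ Strichartz estimate. In the plane, \eqref{linear} gives
\begin{equation*}
 \iint_{\{|v|>\lambda\}}|v|^3\dd x\dd t\lesssim M\norm{G}{L^1}+\frac{M^2}{\lambda}.
\end{equation*}
The restriction to $\{|v|>\lambda\}$ is necessary for a bound uniform in $I$, even for zero data. Indeed, a free Gaussian has $\norm{v(t)}{L^3}^3\sim t^{-1}$ for large $t$.
\end{remark}

\subsection{Hamiltonian systems and other nonlinearities}
The local part of the argument applies to systems
\begin{equation}\label{sys}
 \ii\partial_tu+\Delta u=F(u),\qquad u:I\times\R^d\to\C^N,
\end{equation}
where $F(0)=0$ and
\begin{equation}\label{F}
 |F(z)-F(z')|\le C_F(|z|+|z'|)^{p-1}|z-z'|,\qquad \operatorname{Im}\bigl(\bar z\cdot F(z)\bigr)=0 .
\end{equation}
Weak and strong solutions are defined as before. No sign condition is imposed in the next two theorems.

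\begin{theorem}[Continuous weak solutions]\label{thm:cont}
Assume \eqref{F}. Every weak solution of \eqref{sys} in $C(I;L^2)$ is strong.
\end{theorem}

\begin{theorem}[Weak--strong stability]\label{thm:stab}
Assume \eqref{F}, and let $U$ be a strong solution of \eqref{sys} on $I=[0,T]$. Let $u_n$ belong to the class \eqref{weak} and satisfy
\begin{equation*}
 \ii\partial_tu_n+\Delta u_n=F(u_n)+R_n,\qquad \norm{R_n}{L^1(I\times\R^d)}\to0 .
\end{equation*}
Suppose that $u_n(0)\rightharpoonup U(0)$ in $L^2$, and that
\begin{equation*}
 \limsup_{n\to\infty}\norm{u_n}{L^\infty(I;L^2)}\le\norm{U(0)}{L^2}.
\end{equation*}
Then $u_n\to U$ in $L^\infty(I;L^2)\cap L^p(I\times\R^d)$.
\end{theorem}

No uniform bound for $\norm{u_n}{L^p}$ is assumed. Taking a constant sequence gives weak--strong uniqueness for weak solutions whose mass never exceeds its initial value.

Combining our argument with the global theory of Wang~\cite[Theorem~1.5]{W} gives the following analogue of Theorem~\ref{thm:main}.

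\begin{theorem}[Hamiltonian systems]\label{thm:ham}
Let $d=2$, let $W:\C^N\to[0,\infty)$ be a polynomial of bidegree $(2,2)$, and let $F=\partial_{\bar z}W$. Then every weak solution of \eqref{sys} is strong. In particular, weak solutions are determined by their initial data.
\end{theorem}

\subsection{The focusing threshold}
Consider now
\begin{equation}\label{foc}
 \ii\partial_tu+\Delta u=-|u|^{p-1}u,
\end{equation}
and let $Q$ be the positive radial $H^1$ solution of $\Delta Q+Q^p=Q$.

\begin{theorem}[Sharp mass bound]\label{thm:foc}
\leavevmode
\begin{enumerate}
\item[(i)] Every weak solution of \eqref{foc} with $\norm{u}{L^\infty(I;L^2)}\le\norm{Q}{L^2}$ is strong.
\item[(ii)] For every $\eta>0$, there are two distinct weak solutions of \eqref{foc} on a common interval $[0,T]$, with the same initial datum and with $L^\infty([0,T];L^2)$ norms at most $\norm{Q}{L^2}+\eta$.
\end{enumerate}
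\end{theorem}

Part (ii) is a short consequence of the log-log bound of Merle and Rapha\"el. For $d=2$, that bound depends on a spectral property which was verified with numerical assistance in~\cite{FMR}. No other statement in this paper uses it.

\subsection{Earlier results and the contribution of the paper}
The local theory of strong solutions is due to Cazenave--Weissler~\cite{CW}. The large-data theory in dimensions one and two is due to Dodson~\cite{D1,D2,D3}. Wang~\cite{W} recently gave a direct proof in the planar defocusing case and extended it to Hamiltonian systems. In all these works, uniqueness refers to strong solutions. Wang also constructed distributional solutions of infinite mass that blow up in a negative Sobolev norm. Our starting point was to ask what can be said about distributional solutions whose mass stays bounded.

The problem of removing auxiliary spaces from uniqueness statements was raised by Kato~\cite{Kato}. It was studied further by Furioli--Terraneo~\cite{FT}, Rogers~\cite{R}, Win--Tsutsumi~\cite{WT} and Han--Fang~\cite{HF}, among others. For the equations considered here, that literature works in $C(I;H^s)$ with $s>0$ large enough that $H^s\subset L^p$. This requires $s\ge1/3$ for $d=2$ and $s\ge3/10$ for $d=1$. All those classes are contained in the class of Theorem~\ref{thm:cont}. To our knowledge, uniqueness in \eqref{weak} was not previously known in either dimension, even for small continuous solutions. In the opposite direction, Christ~\cite{Christ} found nonuniqueness below $L^2$ for the periodic cubic equation, with a generalized interpretation of the nonlinearity.

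Two earlier ideas enter the proof of Theorem~\ref{thm:linear}. Pairing a retarded with an advanced Duhamel integral goes back to Colliander--Keel--Staffilani--Takaoka--Tao~\cite{CKSTT}. The summation over scales is modeled on the Wolff potential~\cite{HW}, and on the stopping-time estimates for wavelet coefficients of $BV$ functions in~\cite{CDDD}. What is new here is the use of the forcing as a clock for the Haar expansion, and the resulting inequality \eqref{linear}.

We use the large-data theorems above as input and do not reprove them. We do not treat solutions for which $|u|^p$ is only locally integrable in space. The restriction $d\le2$ is used in \eqref{kernel} and \eqref{bessel-alpha}, and we make no claim for $d\ge3$.

\subsection{Road map of the proofs}
We describe the planar case.

\textit{Integrable forcing.}
The dispersive kernel $|t-s|^{-1}$ is not integrable, so Duhamel's formula alone gives little for $G\in L^1_{t,x}$. Write $f(t)=e^{-\ii t\Delta}v(t)$. If we expand
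\begin{equation*}
 \int\norm{f(t)-f(t-\tau)}{L^2}^2\dd t
\end{equation*}
and subtract $\tau$ times the square of the total increment of $f$, the kernel acquires the factor $\min\{\tau,|t-s|\}$. This cancels the singularity and yields a weak-$L^3$ estimate (Lemma~\ref{lem:dd}).

That estimate is not enough. It spends the whole of $\norm{G}{L^1}$ at every dyadic height, so it cannot be summed. We therefore bisect $I$ repeatedly into intervals carrying equal shares of the forcing, and expand $f$ in the corresponding Haar series. The contribution of each height is charged to particular Haar coefficients. Bessel's inequality then bounds the total by $M\norm{G}{L^1}$.

\textit{The nonlinear equation.}
Near a time where $u$ is continuous in $L^2$, it differs from a free wave by a function of small mass. We place the part of $F(u)$ with $|u|\le\lambda$ in $L^{4/3}$, and the rest in $L^1$. Estimate \eqref{linear} then bounds $\Phi_\lambda(u)$ uniformly in $\lambda$, so $u\in L^4$ near that time. Finally, Baire's theorem and the global theory of strong solutions produce a time of continuity in any nonempty set of singular times. Hence there are no singular times.

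\subsection{Organization of the proofs}
Section~\ref{sec:tools} recalls the linear estimates and the local theory. Section~\ref{sec:dd} proves the weak-type estimate, and Section~\ref{sec:linear} proves Theorem~\ref{thm:linear}. Section~\ref{sec:cont} proves Theorem~\ref{thm:cont}. Theorems~\ref{thm:main} and~\ref{thm:ham} are proved in Section~\ref{sec:global}, Theorem~\ref{thm:foc} in Section~\ref{sec:foc}, and Theorem~\ref{thm:stab} in Section~\ref{sec:stab}.

\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item We write $S(t)=e^{\ii t\Delta}$, $\mathcal L=\ii\partial_t+\Delta$ and $q'=q/p$.
\item The norm $\norm{\cdot}{r}$ is that of $L^r(\R^d)$, and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\R^d)$. Functions may take values in $\C^N$.
\item The Lebesgue measure of a set $E$ is $|E|$. Level sets are taken in spacetime unless indicated otherwise.
\item Implicit constants are absolute in Sections~\ref{sec:dd} and~\ref{sec:linear}. Later they may depend on $C_F$.
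\end{itemize}

\section{Analytic tools and local solutions}\label{sec:tools}

\subsection{Linear estimates}
We use the dispersive estimate
\begin{equation}\label{disp}
 \norm{S(t)\phi}{\infty}\le(4\pi|t|)^{-d/2}\norm{\phi}{1}
\end{equation}
and the following Strichartz estimates~\cite{KT}:
\begin{gather}
 \norm{S(t)\phi}{L^q(\R\times\R^d)}+\norm{S(t)\phi}{L^p(\R;L^{2p})}\lesssim\norm{\phi}{2},\label{str}\\
 \Bigl\|\int_a^tS(t-s)G(s)\dd s\Bigr\|_{C(I;L^2)\cap L^q(I\times\R^d)}\lesssim\norm{G}{L^{q'}(I\times\R^d)},\qquad a\in I.\label{inh}
\end{gather}
The pairs $(q,q)$ and $(p,2p)$ are admissible and are not endpoints.

Fix a nonnegative $\rho\in C_c^\infty(\R^d)$ of integral one. A subscript $\varepsilon$ denotes spatial convolution with $\varepsilon^{-d}\rho(\cdot/\varepsilon)$.

\begin{lemma}\label{lem:rep}
Let $v\in L^\infty(I;L^2)$ satisfy $\mathcal Lv=G\in L^1(I\times\R^d)+L^{q'}(I\times\R^d)$. After a change on a null set of times, $v$ is weakly continuous in $L^2$, and $\norm{v(t)}{2}\le\norm{v}{L^\infty(I;L^2)}$ for every $t\in I$. Moreover, $G_\varepsilon\in L^1(I;L^2)$ and
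\begin{equation}\label{duh}
 S(-t)v_\varepsilon(t)-S(-a)v_\varepsilon(a)=-\ii\int_a^tS(-s)G_\varepsilon(s)\dd s,\qquad a,t\in I .
\end{equation}
If $G\in L^{q'}(I\times\R^d)$, then $v\in C(I;L^2)\cap L^q(I\times\R^d)$.
\end{lemma}

\begin{proof}
For each test function $\varphi$, the equation shows that $\langle v(t),\varphi\rangle$ has an integrable derivative. Together with the $L^2$ bound and density, this gives the weakly continuous representative.

Young's inequality gives $G_\varepsilon\in L^1(I;L^2)$ and $v_\varepsilon\in L^\infty(I;H^2)$. Thus $v_\varepsilon$ is absolutely continuous in $L^2$, and \eqref{duh} follows by differentiation. For the last assertion, let $\varepsilon\to0$ and use \eqref{str} and \eqref{inh}.
\end{proof}

In particular, a weak solution that belongs to $L^q(I\times\R^d)$ is strong on $I$, including the endpoints.

\subsection{Local theory}
The next proposition is the standard result of~\cite{CW}. Its proof, a contraction argument based on \eqref{str} and \eqref{inh}, uses only \eqref{F}.

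\begin{proposition}\label{prop:local}
Assume \eqref{F}. Strong solutions of \eqref{sys} conserve mass, and two of them that agree at one time coincide. For every $\phi_0\in L^2$ there is $\delta>0$ such that each datum $\phi$ with $\norm{\phi-\phi_0}{2}\le\delta$ has a strong solution $u$ on $[-\delta,\delta]$. The map $(t,\phi)\mapsto u(t)$ is continuous into $L^2$.
\end{proposition}

\section{A double Duhamel identity}\label{sec:dd}

The following estimate involves the final value of the solution, but not its mass at intermediate times. This feature will be essential in Section~\ref{sec:linear}.

\begin{lemma}\label{lem:dd}
Let $I=[a,b]$ and $w\in L^\infty(I;L^2)$. Suppose that $w(a)=0$, $\mathcal Lw=G$ and $\norm{G}{L^1(I\times\R^d)}\le\nu$, where $\nu>0$. Then, for every $\mu>0$,
\begin{equation}\label{dd}
 \bigl|\{|w|>\mu\}\bigr|\lesssim\frac{\nu^\alpha}{\mu^{\alpha+2}}\bigl(\norm{w(b)}{2}^2+\mu\nu\bigr).
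\end{equation}
\end{lemma}

\begin{proof}
Mollification increases neither $\norm{G}{L^1}$ nor $\norm{w(b)}{2}$, and $w_\varepsilon\to w$ almost everywhere along a sequence. By Fatou's lemma, we may therefore assume that $G\in L^1(I;L^2)$. Extend $G$ by zero and set
\begin{equation*}
 f(t):=-\ii\int_{-\infty}^tS(-s)G(s)\dd s,\qquad
 K(s,s'):=\bigl\langle S(-s)G(s),S(-s')G(s')\bigr\rangle .
\end{equation*}
Then $w(t)=S(t)f(t)$ on $I$. The kernel $K$ is integrable on $\R^2$, and $\iint K=\norm{w(b)}{2}^2$.

Fix $\tau>0$. The set of $t$ for which both $s$ and $s'$ lie in $[t-\tau,t]$ has length $\tau-\min\{\tau,|s-s'|\}$. Fubini's theorem gives the identity
\begin{equation}\label{identity}
 \int_\R\norm{f(t)-f(t-\tau)}{2}^2\dd t
 =\tau\norm{w(b)}{2}^2-\iint\min\{\tau,|s-s'|\}K(s,s')\dd s\dd s' .
\end{equation}
By \eqref{disp}, $|K(s,s')|\le|s-s'|^{-d/2}\norm{G(s)}{1}\norm{G(s')}{1}$. Since $d\le2$,
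\begin{equation}\label{kernel}
 \min\{\tau,r\}\,r^{-d/2}\le\tau^{1-d/2}\qquad(r>0).
\end{equation}
Thus the left side of \eqref{identity} is at most $\tau\norm{w(b)}{2}^2+\tau^{1-d/2}\nu^2$.

Now choose $\tau=(\nu/\mu)^\alpha$, so that $\tau^{-d/2}\nu=\mu$. By \eqref{disp} again,
\begin{equation*}
 \norm{S(t)f(t-\tau)}{\infty}\le(4\pi\tau)^{-d/2}\nu\le\frac\mu2 .
\end{equation*}
Hence $|S(t)(f(t)-f(t-\tau))|>\mu/2$ wherever $|w|>\mu$. Chebyshev's inequality yields
\begin{equation*}
 \bigl|\{|w|>\mu\}\bigr|\le4\mu^{-2}\tau\bigl(\norm{w(b)}{2}^2+\mu\nu\bigr),
\end{equation*}
which is \eqref{dd}.
\end{proof}

\section{The Strichartz inequality with integrable forcing}\label{sec:linear}

In this section we prove Theorem~\ref{thm:linear}. Write $I=[a,b]$ and assume that $M>0$. By mollification and Fatou's lemma, it suffices to treat the case where $G\in L^1(I;L^1\cap L^2)$ and $\norm{v(t)}{2}^2\le M$ for all $t\in I$.

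Extend $G$ by zero outside $I$, and extend $v$ by the free evolution. Then
\begin{equation*}
 f(t):=S(-t)v(t)
\end{equation*}
is an absolutely continuous map from $\R$ to $L^2$, with $\norm{f(t)}{2}^2\le M$ and $f'(t)=-\ii S(-t)G(t)$. Norms and level sets of $v$ are still taken on $I\times\R^d$.

\subsection{Reduction to large heights}
Set
\begin{equation*}
 \nu:=\norm{G}{L^1}+\frac{16M}{\lambda},\qquad \Lambda:=\frac{16M}{\nu}\le\lambda .
\end{equation*}
Since $\Phi_\lambda\le(\lambda/\Lambda)\Phi_\Lambda$, estimate \eqref{linear} will follow from
\begin{equation}\label{goal}
 \Phi_\Lambda(v)\lesssim M^{\alpha+1}.
\end{equation}
The layer-cake formula gives
\begin{equation}\label{split}
 \Phi_\Lambda(v)=\iint\min\{|v|,\Lambda\}^q\dd x\dd t
 +p\Lambda\int_\Lambda^\infty\mu^{p-1}\bigl|\{|v|>\mu\}\bigr|\dd\mu .
\end{equation}

For the first term, write $v=S(t)f(a)+w$. By \eqref{str}, the free wave contributes $\lesssim M^{q/2}=M^{\alpha+1}$. For $\mu\le\Lambda$, Lemma~\ref{lem:dd} gives $|\{|w|>\mu\}|\lesssim M\nu^\alpha\mu^{-\alpha-2}$. Since $p=2\alpha+1$,
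\begin{equation*}
 \iint\min\{|w|,\Lambda\}^q\dd x\dd t\lesssim M\nu^\alpha\int_0^\Lambda\mu^{\alpha-1}\dd\mu\lesssim M^{\alpha+1}.
\end{equation*}
To obtain \eqref{goal}, it therefore remains to prove
\begin{equation}\label{high}
 \int_\Lambda^\infty\mu^{p-1}\bigl|\{|v|>\mu\}\bigr|\dd\mu\lesssim M^\alpha\nu .
\end{equation}

\subsection{A Haar expansion adapted to the forcing}
For $t\in\R$, define
\begin{equation*}
 \omega(t):=\norm{G(t)}{1}+\frac{16M}{\lambda|I|},\qquad \sigma(t):=\int_a^t\omega(s)\dd s .
\end{equation*}
The map $\sigma$ is an increasing homeomorphism of $\R$, and $\sigma(I)=[0,\nu]$. For $k\ge0$, the \emph{intervals of level $k$} are
\begin{equation*}
 J=\sigma^{-1}\bigl([j2^{-k}\nu,(j+1)2^{-k}\nu)\bigr),\qquad j\in\mathbb Z .
\end{equation*}
Let $J^-$ and $J^+$ be the left and right neighbors of $J$ at the same level, and put
\begin{equation*}
 \delta_J:=\int_J\omega(t)\dd t=2^{-k}\nu,\qquad
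 f_J:=\frac1{\delta_J}\int_Jf(t)\,\omega(t)\dd t .
\end{equation*}
The intervals contained in $I$ form a binary tree $\mathcal D$. We identify its root $[a,b)$ with $I$. Define
\begin{equation*}
 e_I:=4\sqrt M,\qquad
 e_J:=\norm{f_J-f_{J^-}}{2}+\norm{f_{J^+}-f_J}{2}\quad(J\in\mathcal D,\ J\ne I).
\end{equation*}
Note that $e_J\le4\sqrt M$ for every $J\in\mathcal D$.

\begin{lemma}\label{lem:bessel}
We have $\sum_{J\in\mathcal D}\delta_Je_J^2\lesssim M\nu$. Consequently, since $\alpha\ge1$,
\begin{equation}\label{bessel-alpha}
 \sum_{J\in\mathcal D}\delta_Je_J^{2\alpha}\lesssim M^\alpha\nu .
\end{equation}
\end{lemma}

\begin{proof}
We work in the Hilbert space $L^2(\R;L^2)$, whose norm we denote by $\|\cdot\|$. Let $g=\mathbf 1_{[-\nu,2\nu)}\,(f\circ\sigma^{-1})$. Let $E_k$ average over the intervals $[j2^{-k}\nu,(j+1)2^{-k}\nu)$. The functions
\begin{equation*}
 g_0:=E_0g,\qquad g_l:=E_lg-E_{l-1}g\quad(l\ge1)
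\end{equation*}
are orthogonal, so $\sum_l\|g_l\|^2\le\|g\|^2\le3M\nu$.

Let $T_k$ be translation by $2^{-k}\nu$, and let $l\le k$. Since $g_l$ is constant on intervals of length $2^{-l}\nu$, the function $T_kg_l-g_l$ vanishes except on a fraction $2^{l-k}$ of each of them. There it is the difference of two adjacent values of $g_l$. Hence
\begin{equation*}
 \|T_kg_l-g_l\|\le2\cdot2^{(l-k)/2}\|g_l\| .
\end{equation*}
For $k\ge1$, summing over the intervals of level $k$ in $\mathcal D$ gives
\begin{equation*}
 \sum_J\delta_Je_J^2\le4\|T_kE_kg-E_kg\|^2\le16\Bigl(\sum_{l\le k}2^{(l-k)/2}\|g_l\|\Bigr)^2 .
\end{equation*}
Now sum over $k$ using Young's inequality for sequences. The root contributes $16M\nu$.
\end{proof}

Let $\hat J$ denote the parent of $J$, and set
\begin{equation*}
 c_I:=f_I,\qquad c_J:=f_J-f_{\hat J}\quad(J\ne I),\qquad c_J':=f_{J^-}-f_J .
\end{equation*}
For $J\ne I$, the vector $c_J$ is half the difference between $f_J$ and the average over the sibling of $J$. Thus $\norm{c_J}{2}\le e_J$ and $\norm{c_J'}{2}\le e_J$ for all $J\in\mathcal D$. By \eqref{str}, the functions
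\begin{equation*}
 h_J(t,x):=\mathbf 1_J(t)\bigl(|S(t)c_J(x)|+|S(t)c_J'(x)|\bigr)
\end{equation*}
satisfy
\begin{equation}\label{hJ}
 \norm{h_J}{L^\infty(I;L^2)}\le2e_J,\qquad \norm{h_J}{L^p(I;L^{2p})}\lesssim e_J .
\end{equation}

\subsection{The stopping intervals}
Fix $\mu\ge\Lambda$. Call $J\in\mathcal D$ \emph{good} if
\begin{equation*}
 e_J^2\le\mu\delta_J,
\end{equation*}
and \emph{bad} otherwise. The root is good, by the definition of $\Lambda$.

Let $\mathcal S_\mu$ be the family of maximal intervals in $\mathcal D$ that have a bad child. These intervals are disjoint. Each of them is good, and so are all its ancestors: otherwise the parent of a bad one would contradict maximality. If $t$ lies in no interval of $\mathcal S_\mu$, then all intervals of $\mathcal D$ containing $t$ are good. Put
\begin{equation*}
 H_\mu:=\sum_{J\text{ good}}h_J,\qquad w_J(t):=S(t)\bigl(f(t)-f_{J^-}\bigr)\quad(t\in J).
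\end{equation*}

If $t\in[a,b)$ lies in no interval of $\mathcal S_\mu$, continuity of $f$ gives $f(t)=\sum_{J\ni t}c_J$ in $L^2$. If $t\in J\in\mathcal S_\mu$, then
\begin{equation*}
 f(t)=\sum_{J'\supseteq J}c_{J'}+c_J'+\bigl(f(t)-f_{J^-}\bigr).
\end{equation*}
Therefore, almost everywhere on $I\times\R^d$,
\begin{equation}\label{pointwise}
 |v|\le H_\mu+\sum_{J\in\mathcal S_\mu}\mathbf 1_J|w_J| .
\end{equation}
We estimate the two terms separately.

\begin{lemma}\label{lem:stop}
For every $J\in\mathcal S_\mu$,
\begin{equation*}
 \bigl|\{(t,x)\in J\times\R^d:|w_J|>\mu/2\}\bigr|\lesssim(\delta_J/\mu)^{\alpha+1}.
\end{equation*}
\end{lemma}

\begin{proof}
Define
\begin{equation*}
 \chi(t):=\frac1{\delta_J}\int_{-\infty}^t\bigl(\mathbf 1_{J^-}-\mathbf 1_{J^+}\bigr)(s)\,\omega(s)\dd s .
\end{equation*}
Then $0\le\chi\le1$, $\chi=1$ on $J$, and $\chi=0$ outside $J^-\cup J\cup J^+$. Integration by parts gives
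\begin{equation*}
 \int_{-\infty}^t\chi f'\dd s=f(t)-f_{J^-}\quad(t\in J),\qquad
 \int_\R\chi f'\dd s=f_{J^+}-f_{J^-}.
\end{equation*}
Thus $w_J$ is the restriction to $J$ of the solution of $\mathcal Lw=\chi G$ on the closure of $J^-\cup J\cup J^+$ that vanishes at the left endpoint.

We have $\norm{\chi G}{L^1}\le3\delta_J$. Since $J$ is good, the mass of this solution at the right endpoint is
\begin{equation*}
 \norm{f_{J^+}-f_{J^-}}{2}^2\le e_J^2\le\mu\delta_J .
\end{equation*}
The conclusion follows from Lemma~\ref{lem:dd}.
\end{proof}

\begin{lemma}\label{lem:good}
We have
\begin{equation*}
 \bigl|\{H_\mu>\mu/2\}\bigr|\lesssim\mu^{-q}\sum_{J\text{ good}}(\mu\delta_J)^{1/2}e_J^p .
\end{equation*}
\end{lemma}

\begin{proof}
Let $h_k$ be the sum of the $h_J$ over good intervals of level $k$. Set
\begin{equation*}
 \beta_k:=(2^{-k}\mu\nu)^{1/2},\qquad Z(t):=\sum_{k\ge0}\beta_k\norm{h_k(t)}{2p}^p .
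\end{equation*}
At a given time, at most one interval of each level contributes. Hence \eqref{hJ} gives
\begin{equation}\label{Z}
 \norm{h_k(t)}{2}\le2\beta_k,\qquad \int_IZ(t)\dd t\lesssim\sum_{J\text{ good}}(\mu\delta_J)^{1/2}e_J^p .
\end{equation}

Fix $t$ with $0<Z(t)<\infty$. For any $\beta>0$, summing geometric series yields
\begin{equation*}
 \Bigl\|\sum_{\beta_k\le\beta}h_k(t)\Bigr\|_2\lesssim\beta,\qquad
 \Bigl\|\sum_{\beta_k>\beta}h_k(t)\Bigr\|_{2p}\le\sum_{\beta_k>\beta}\Bigl(\frac{Z(t)}{\beta_k}\Bigr)^{1/p}\lesssim\Bigl(\frac{Z(t)}{\beta}\Bigr)^{1/p}.
\end{equation*}
By Chebyshev's inequality in $x$,
\begin{equation*}
 \bigl|\{x:H_\mu(t,x)>\mu/2\}\bigr|\lesssim\frac{\beta^2}{\mu^2}+\frac{Z(t)^2}{\beta^2\mu^{2p}} .
\end{equation*}
Taking $\beta^2=Z(t)\mu^{1-p}$ makes both terms equal to $\mu^{-q}Z(t)$. The resulting bound is trivial when $Z(t)$ is $0$ or $\infty$. Integrate in $t$ and use \eqref{Z}.
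\end{proof}

\subsection{Summation over heights}
\begin{proof}[Proof of Theorem~\ref{thm:linear}]
An interval $J$ is good exactly when $\mu\ge e_J^2/\delta_J$. Lemma~\ref{lem:good} and Tonelli's theorem give
\begin{equation*}
 \int_\Lambda^\infty\mu^{p-1}\bigl|\{H_\mu>\mu/2\}\bigr|\dd\mu
 \lesssim\sum_{J\in\mathcal D,\ e_J>0}\delta_J^{1/2}e_J^p\int_{e_J^2/\delta_J}^\infty\mu^{-3/2}\dd\mu
 =2\sum_{J\in\mathcal D}\delta_Je_J^{2\alpha}.
\end{equation*}

For the remaining term of \eqref{pointwise}, assign to each $J\in\mathcal S_\mu$ a bad child $J'$. This assignment is injective. Moreover, $\delta_J=2\delta_{J'}$ and $\mu<e_{J'}^2/\delta_{J'}$. By Lemma~\ref{lem:stop}, the stopping intervals contribute at most a constant times
\begin{equation*}
 \int_\Lambda^\infty\mu^{p-1}\sum_{J\in\mathcal S_\mu}\Bigl(\frac{\delta_J}{\mu}\Bigr)^{\alpha+1}\dd\mu
 \lesssim\sum_{J'\in\mathcal D}\delta_{J'}^{\alpha+1}\int_0^{e_{J'}^2/\delta_{J'}}\mu^{\alpha-1}\dd\mu
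 =\frac1\alpha\sum_{J'\in\mathcal D}\delta_{J'}e_{J'}^{2\alpha}.
\end{equation*}
Both sums are $\lesssim M^\alpha\nu$ by \eqref{bessel-alpha}. This proves \eqref{high}. Inserting it in \eqref{split} gives \eqref{goal}, and hence \eqref{linear}.
\end{proof}

\section{Regularity at times of continuity}\label{sec:cont}

We now return to \eqref{sys} and assume \eqref{F}. We allow a residual term, which will be needed in Section~\ref{sec:stab}.

\begin{lemma}\label{lem:small}
There is $\epsilon\in(0,1)$, depending only on $C_F$, with the following property. Let $u$ belong to the class \eqref{weak} and satisfy $\mathcal Lu=F(u)+R$ with $R\in L^1(I\times\R^d)$. Suppose that a free solution $y(t)=S(t)\phi$, with $\phi\in L^2$, satisfies
\begin{equation}\label{small}
 \norm{u-y}{L^\infty(I;L^2)}\le\epsilon,\qquad \norm{y}{L^q(I\times\R^d)}\le\epsilon .
\end{equation}
Then $\Phi_\lambda(u)\le1$ for every $\lambda>0$ with $\lambda\norm{R}{L^1}\le\epsilon^2$.
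\end{lemma}

\begin{proof}
We use a continuity argument in the height $\lambda$. Since $u\in L^p$, the function $\lambda\mapsto\Phi_\lambda(u)$ is finite and continuous, and it tends to zero as $\lambda\to0$. It therefore suffices to prove that, when $\lambda\norm{R}{L^1}\le\epsilon^2$,
\begin{equation}\label{boot}
 \Phi_\lambda(u)\le\epsilon^p\quad\Longrightarrow\quad\Phi_\lambda(u)\le\tfrac12\epsilon^p .
\end{equation}

Assume the first inequality, and split the forcing into
\begin{equation*}
 G_1:=F(u)\mathbf 1_{\{|u|>\lambda\}}+R,\qquad G_2:=F(u)\mathbf 1_{\{|u|\le\lambda\}} .
\end{equation*}
Since $|F(u)|\le C_F|u|^p$, $p\ge3$ and $p^2/q\ge2$,
\begin{equation*}
 \lambda\norm{G_1}{L^1}\lesssim\Phi_\lambda(u)+\epsilon^2\lesssim\epsilon^2,\qquad
 \norm{G_2}{L^{q'}}\lesssim\Phi_\lambda(u)^{p/q}\le\epsilon^2 .
\end{equation*}
Let $a$ be the left endpoint of $I$, and put
\begin{equation*}
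 w(t):=y(t)-\ii\int_a^tS(t-s)G_2(s)\dd s,\qquad v:=u-w .
\end{equation*}
By \eqref{inh} and \eqref{small}, we have $\norm{w}{L^q}\lesssim\epsilon$ and $\norm{v}{L^\infty(I;L^2)}\lesssim\epsilon$. Also $\mathcal Lv=G_1$. Theorem~\ref{thm:linear} gives
\begin{equation*}
 \Phi_\lambda(v)\lesssim\epsilon^{2\alpha}\bigl(\epsilon^2+\epsilon^2\bigr)\lesssim\epsilon^{p+1}.
\end{equation*}
The function $r\mapsto r^p\min\{r,\lambda\}$ is increasing, and it grows by a factor of at most $2^q$ when $r$ doubles. Hence
\begin{equation*}
 \Phi_\lambda(u)\lesssim\Phi_\lambda(v)+\norm{w}{L^q}^q\lesssim\epsilon^{p+1}.
\end{equation*}
The implicit constant is independent of $\lambda$ and $\epsilon$, so \eqref{boot} holds for small $\epsilon$.
\end{proof}

Let $u$ be a weak solution on $I$. We call $t_0\in I$ \emph{regular} if $u\in L^q(J\times\R^d)$ for some neighborhood $J$ of $t_0$ relative to $I$, and \emph{singular} otherwise. By compactness and Lemma~\ref{lem:rep}, $u$ is strong on every compact interval of regular times.

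\begin{proposition}\label{prop:regular}
If $t\mapsto u(t)$ is continuous at $t_0$ in the norm of $L^2$, then $t_0$ is regular.
\end{proposition}

\begin{proof}
The free solution $y(t)=S(t-t_0)u(t_0)$ satisfies \eqref{small} on a sufficiently small compact neighborhood of $t_0$ in $I$. Apply Lemma~\ref{lem:small} there with $R=0$. It gives $\Phi_\lambda(u)\le1$ for every $\lambda$, and monotone convergence yields $\norm{u}{L^q}\le1$ on that neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
By Proposition~\ref{prop:regular}, every time in $I$ is regular.
\end{proof}

\section{Exclusion of singular times}\label{sec:global}

The global theory enters only through the following criterion.

\begin{proposition}\label{prop:baire}
Let $u$ be a weak solution of \eqref{sys} on $I$. Suppose that
\begin{equation}\label{extend}
 u\in L^q((a,b)\times\R^d)\quad\text{for every interval $(a,b)\subset I$ of regular times.}
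\end{equation}
Then $u$ is strong on $I$.
\end{proposition}

\begin{proof}
The set $\Sigma$ of singular times is compact. Suppose that it is nonempty. Since $u$ is weakly continuous, $t\mapsto\norm{u(t)}{2}$ is lower semicontinuous. By Baire's theorem, its restriction to $\Sigma$ is continuous at some $t_0\in\Sigma$. Weak convergence and convergence of norms then give
\begin{equation}\label{onSigma}
 u(s)\to u(t_0)\ \text{ in }L^2\qquad(s\to t_0,\ s\in\Sigma).
\end{equation}

Now let $t_n\to t_0$ with $t_n\in I\setminus\Sigma$. Among the points of $\Sigma$ in the closed interval between $t_0$ and $t_n$, let $s_n$ be the one nearest to $t_n$. Then $s_n\to t_0$, and all times strictly between $s_n$ and $t_n$ are regular. By \eqref{extend} and Lemma~\ref{lem:rep}, $u$ is strong on the closed interval with endpoints $s_n$ and $t_n$.

The lengths of these intervals tend to zero, and $u(s_n)\to u(t_0)$ by \eqref{onSigma}. Proposition~\ref{prop:local} therefore gives $u(t_n)\to u(t_0)$ in $L^2$. Together with \eqref{onSigma}, this shows that $u$ is continuous at $t_0$. By Proposition~\ref{prop:regular}, $t_0$ is regular, which is a contradiction.
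\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\cite{D1} for $d=1$ and~\cite{D2} for $d=2$, every $L^2$ datum for \eqref{nls} has a solution in $C(\R;L^2)\cap L^q(\R\times\R^d)$. On an interval of regular times, a weak solution agrees with such a global solution, by Proposition~\ref{prop:local}. Thus \eqref{extend} holds, and Proposition~\ref{prop:baire} applies. Existence, uniqueness and conservation of mass now follow from the corresponding facts for strong solutions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ham}]
The map $F$ is a homogeneous cubic polynomial, and Euler's identity gives $\bar z\cdot F(z)=2W(z)\in\R$. Hence \eqref{F} holds. By~\cite[Theorem~1.5]{W}, every datum in $L^2(\R^2;\C^N)$ has a solution in $C(\R;L^2)\cap L^4(\R\times\R^2)$. This gives \eqref{extend} as before.
\end{proof}

\section{The focusing equation}\label{sec:foc}

We use three known results on \eqref{foc}.
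\begin{enumerate}
\item[(a)] If $\norm{u_0}{2}<\norm{Q}{2}$, the strong solution is global and belongs to $L^q(\R\times\R^d)$; see~\cite{D3}.
\item[(b)] A strong solution with $\norm{u_0}{2}=\norm{Q}{2}$ that blows up at a finite time $t_*$ is a pseudoconformal transform of a soliton; see~\cite{D4} for $d=1$ and~\cite{D5} for $d=2$. In particular, for some $c>0$ and some path $x(t)$,
\begin{equation*}
 |u(t,x)|=\ell(t)^{-d/2}\,Q\Bigl(\frac{x-x(t)}{\ell(t)}\Bigr),\qquad \ell(t)=c|t-t_*| .
\end{equation*}
\item[(c)] If $u_0\in H^1$ has negative energy and $\norm{u_0}{2}-\norm{Q}{2}$ is sufficiently small, the solution blows up at a finite time $T>0$. For $t$ near $T$,
\begin{equation*}
 \norm{\nabla u(t)}{2}\lesssim\Bigl(\frac{\log|\log(T-t)|}{T-t}\Bigr)^{1/2};
\end{equation*}
see~\cite{MR1,MR2}, and~\cite{FMR} for the spectral property when $d=2$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:foc}]
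\textit{Part (i).}
We verify \eqref{extend}. On an interval $(a,b)$ of regular times, $u$ is locally strong and has constant mass. If its $L^q$ norm on $(a,b)$ were infinite, one endpoint $t_*$ would be a blow-up time. By (a), we would have $\norm{u(t)}{2}=\norm{Q}{2}$ on $(a,b)$. Then (b) would give
\begin{equation*}
 \norm{u(t)}{p}^p=\norm{Q}{p}^p\,\bigl(c|t-t_*|\bigr)^{d/2-2}.
\end{equation*}
This is not integrable at $t_*$, contrary to \eqref{weak}. Proposition~\ref{prop:baire} now applies.

\textit{Part (ii).}
Take $u_0=(1+\kappa)Q$ with $\kappa>0$ so small that (c) applies and $\norm{u_0}{2}\le\norm{Q}{2}+\eta$. This datum has negative energy. The Gagliardo--Nirenberg inequality gives
\begin{equation*}
 \norm{u(t)}{p}^p\lesssim_{u_0}\norm{\nabla u(t)}{2}^{2-d/2}.
\end{equation*}
Since $2-d/2<2$, the bound in (c) shows that $u\in L^p([0,T)\times\R^d)$.

Hence $\widetilde u(t):=\overline{u(T-t)}$ is a weak solution on $[0,T]$. Its initial datum is a weak limit in $L^2$, and has norm at most $\norm{u_0}{2}$. Because $T$ is a blow-up time for $u$, the $L^q$ norm of $\widetilde u$ is infinite on every interval $[0,\delta]$. It therefore differs from the local strong solution with the same datum, which also satisfies the stated mass bound.
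\end{proof}

\section{Convergence of approximate solutions}\label{sec:stab}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $\epsilon$ be as in Lemma~\ref{lem:small}. The orbit of $U$ is compact in $L^2$, and its mass is constant. After dividing $[0,T]$ into finitely many intervals and treating them in order, we may assume that $y(t)=S(t)U(0)$ satisfies
\begin{equation*}
 \norm{U-y}{L^\infty(I;L^2)}\le\epsilon/2,\qquad \norm{y}{L^q(I\times\R^d)}\le\epsilon .
\end{equation*}

\textit{Uniform integrability up to a stopping time.}
The function
\begin{equation*}
 \theta_n(t):=\norm{U(0)}{2}^2-\operatorname{Re}\langle u_n(t),U(t)\rangle
\end{equation*}
is continuous, and $\theta_n(0)\to0$. The hypothesis on the mass gives
\begin{equation}\label{theta}
 \norm{u_n(t)-U(t)}{2}^2\le2\theta_n(t)+o(1),
\end{equation}
uniformly in $t$. For large $n$, let $T_n\in(0,T]$ be maximal with $\theta_n\le\epsilon^2/10$ on $[0,T_n]$. By \eqref{theta}, $u_n$ satisfies \eqref{small} on $[0,T_n]$ once $n$ is large.

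Choose $\lambda_n\to\infty$ with $\lambda_n\norm{R_n}{L^1}\le\epsilon^2$. Lemma~\ref{lem:small} yields
\begin{equation}\label{ui}
 \int_0^{T_n}\!\!\int_{\{|u_n|\le\lambda_n\}}|u_n|^q\dd x\dd t\le1,\qquad
 \int_0^{T_n}\!\!\int_{\{|u_n|>\lambda\}}|u_n|^p\dd x\dd t\le\frac1\lambda\quad(0<\lambda\le\lambda_n).
\end{equation}

\textit{Identification of the limit.}
We claim that
\begin{equation}\label{claim}
 \sup_{0\le t\le T_n}|\theta_n(t)|\to0 .
\end{equation}
It suffices to prove this along a subsequence of any given subsequence, so we may assume that $T_n\to T_*$.

Let $\widetilde u_n$ equal $u_n$ on $[0,T_n]$ and evolve freely on $[T_n,T]$. Put $G_n=\mathbf 1_{[0,T_n]}F(u_n)$. Write $\widetilde u_n=w_n+v_n$, where
\begin{equation*}
 \mathcal Lw_n=G_n\mathbf 1_{\{|u_n|\le\lambda_n\}},\qquad w_n(0)=u_n(0).
\end{equation*}
By \eqref{ui}, the forcing of $w_n$ is bounded in $L^{q'}$. So $w_n$ is bounded in $L^\infty(I;L^2)\cap L^q(I\times\R^d)$, and $\partial_tw_n$ is bounded in $L^{q'}(I;H^{-2})$.

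The local smoothing estimate~\cite{CS} states that $S(t)$ maps $L^2$ boundedly into $L^2(I;H^{1/2}_{\mathrm{loc}})$. Since $q'<2$, the Christ--Kiselev lemma~\cite{CK} and the dual of \eqref{str} transfer this estimate to the Duhamel integral. Thus $w_n$ is also bounded in $L^2(I;H^{1/2}_{\mathrm{loc}})$. By the Aubin--Lions lemma, a subsequence converges in $L^2(I;L^2_{\mathrm{loc}})$ to some $w\in L^\infty(I;L^2)\cap L^q(I\times\R^d)$.

The functions $v_n$ vanish at $t=0$ and are bounded in $L^\infty(I;L^2)$. By \eqref{ui}, $\mathcal Lv_n\to0$ in $L^1$. Lemma~\ref{lem:dd} shows that $v_n\to0$ in measure. After passing to a further subsequence, $\widetilde u_n\to w$ almost everywhere and in $L^1(I;L^1_{\mathrm{loc}})$. The second bound in \eqref{ui} and Vitali's theorem give
\begin{equation*}
 G_n\to\mathbf 1_{[0,T_*]}F(w)\quad\text{in }L^1(I;L^1_{\mathrm{loc}}).
\end{equation*}

For every test function $\varphi$, we may therefore pass to the limit, uniformly in $t$, in
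\begin{equation*}
 \langle\widetilde u_n(t),\varphi\rangle=\langle u_n(0),\varphi\rangle
 +\ii\int_0^t\Bigl(\langle\widetilde u_n,\Delta\varphi\rangle-\langle G_n+\mathbf 1_{[0,T_n]}R_n,\varphi\rangle\Bigr)\dd s .
\end{equation*}
It follows that $\mathcal Lw=\mathbf 1_{[0,T_*]}F(w)$, that $w(0)=U(0)$, and that $\widetilde u_n(t)\rightharpoonup w(t)$ uniformly in $t$. By Lemma~\ref{lem:rep} and Proposition~\ref{prop:local}, $w$ is continuous in $L^2$ and equals $U$ on $[0,T_*]$. Since $T_n\to T_*$ and the orbit of $U$ is compact, \eqref{claim} follows.

\textit{Conclusion.}
By \eqref{claim} and the maximality of $T_n$, we have $T_n=T$ for large $n$. Then \eqref{theta} gives $u_n\to U$ in $L^\infty(I;L^2)$. For each fixed $\lambda$,
\begin{equation*}
 \iint_{\{|u_n-U|\le\lambda\}}|u_n-U|^p\dd x\dd t\le\lambda^{p-2}T\norm{u_n-U}{L^\infty(I;L^2)}^2\to0 .
\end{equation*}
By \eqref{ui} and $U\in L^p$, the integral over the complementary set is small for large $\lambda$, uniformly for large $n$. Hence $u_n\to U$ in $L^p(I\times\R^d)$.
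\end{proof}

\begin{thebibliography}{99}

\bibitem{CW} T. Cazenave and F. B. Weissler. Some remarks on the nonlinear Schr\"odinger equation in the critical case. \emph{Lecture Notes in Math.} 1394, 18--29, Springer, 1989.

\bibitem{Christ} M. Christ. Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation. arXiv:math/0503366, 2005.

\bibitem{CK} M. Christ and A. Kiselev. Maximal functions associated to filtrations. \emph{J. Funct. Anal.} 179:409--425, 2001.

\bibitem{CDDD} A. Cohen, W. Dahmen, I. Daubechies and R. DeVore. Harmonic analysis of the space BV. \emph{Rev. Mat. Iberoamericana} 19:235--263, 2003.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$. \emph{Ann. of Math.} 167:767--865, 2008.

\bibitem{CS} P. Constantin and J.-C. Saut. Local smoothing properties of dispersive equations. \emph{J. Amer. Math. Soc.} 1:413--439, 1988.

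\bibitem{D1} B. Dodson. Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=1$. \emph{Amer. J. Math.} 138:531--569, 2016.

\bibitem{D2} B. Dodson. Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$. \emph{Duke Math. J.} 165:3435--3516, 2016.

\bibitem{D3} B. Dodson. Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state. \emph{Adv. Math.} 285:1589--1618, 2015.

\bibitem{D4} B. Dodson. A determination of the blowup solutions to the focusing, quintic NLS with mass equal to the mass of the soliton. \emph{Anal. PDE} 17, 2024.

\bibitem{D5} B. Dodson. A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton. \emph{Ann. PDE} 9, 2023.

\bibitem{FMR} G. Fibich, F. Merle and P. Rapha\"el. Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schr\"odinger equation. \emph{Phys. D} 220:1--13, 2006.

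\bibitem{FT} G. Furioli and E. Terraneo. Besov spaces and unconditional well-posedness for the nonlinear Schr\"odinger equation in $\dot H^s(\R^n)$. \emph{Commun. Contemp. Math.} 5:349--367, 2003.

\bibitem{HF} Z. Han and D. Fang. On the unconditional uniqueness for NLS in $H^s$. \emph{SIAM J. Math. Anal.} 45:1505--1526, 2013.

\bibitem{HW} L. I. Hedberg and T. H. Wolff. Thin sets in nonlinear potential theory. \emph{Ann. Inst. Fourier} 33:161--187, 1983.

\bibitem{Kato} T. Kato. On nonlinear Schr\"odinger equations, II. $H^s$-solutions and unconditional well-posedness. \emph{J. Anal. Math.} 67:281--306, 1995.

\bibitem{KT} M. Keel and T. Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.} 120:955--980, 1998.

\bibitem{MR1} F. Merle and P. Rapha\"el. Sharp upper bound on the blow-up rate for the critical nonlinear Schr\"odinger equation. \emph{Geom. Funct. Anal.} 13:591--642, 2003.

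\bibitem{MR2} F. Merle and P. Rapha\"el. The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation. \emph{Ann. of Math.} 161:157--222, 2005.

\bibitem{R} K. M. Rogers. Unconditional well-posedness for subcritical NLS in $H^s$. \emph{C. R. Math. Acad. Sci. Paris} 345:395--398, 2007.

\bibitem{W} J. Wang. A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation and its extension to Hamiltonian systems. arXiv:2611.41180, 2026.

\bibitem{WT} Y. Y. S. Win and Y. Tsutsumi. Unconditional uniqueness of solution for the Cauchy problem of the nonlinear Schr\"odinger equation. \emph{Hokkaido Math. J.} 37:839--859, 2008.

\end{thebibliography}
\end{document}
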